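\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{exe}[prop]{Example}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\sH}{\mathsf H}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ng}{\mathcal N(\Gamma)}
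\newcommand{\Ug}{\mathcal U(\Gamma)}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Harm}{Harm}

\begin{document}

\title[Unreduced $L_2$ Hodge theory]{Unreduced $L_2$ Hodge theory for Hodge modules on arbitrary covering spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the unreduced $L_2$ cohomology of a pure Hodge module on any covering space, Galois or not, of a compact K\"ahler manifold, and more generally its cohomology with coefficients in any unitary representation. The Hodge to De Rham spectral sequence degenerates without localization. Each cohomology group is the sum of a Hodge structure of the expected weight and a torsion Hodge structure of weight one less. The reduced cohomology is a polarized Hodge--Lefschetz structure of Hilbert spaces. For mixed Hodge modules we find the smallest localization that yields mixed Hodge structures; Eyssidieux's conjecture over the algebra of affiliated operators is a special case. Examples show that its refinement in Farber's category and its analogue for non-Galois coverings are false.

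\noindent 2020 AMS Classification: 32J27, 32C38, 32S35, 14C30, 46L10.

\noindent Keywords: Hodge modules, $L_2$ cohomology, unitary representations, Novikov--Shubin invariants, hard Lefschetz theorem.
\end{abstract}

\maketitle

The square integrable harmonic forms on a covering space of a compact K\"ahler manifold $X$ have a Hodge decomposition, on which Gromov built \cite{Gro}. They compute only the reduced $L_2$ cohomology. Exact sequences require the unreduced one, which also has a torsion part, the closure of zero. Dingoyan \cite{Din} obtained mixed Hodge structures for complements of normal crossing divisors by working in a quotient category where the torsion vanishes.

For a Galois covering with group $\Gamma$, Eyssidieux \cite[Theorem 1, Corollary 2]{Eys} defined the $L_2$ cohomology of any mixed Hodge module. It is an object of Farber's abelian category $E_f(\Gamma)$, with a real structure and filtrations $W$ and $F$. He left open what structure these data define. He conjectured that they give a mixed Hodge structure after extending scalars from the von Neumann algebra $\Ng$ to the algebra $\Ug$ of affiliated operators \cite[Conjecture 3]{Eys}. He proved this for smooth variations of Hodge structure on submanifolds, and for the two extensions of a smooth variation on $X$ across a normal crossing divisor \cite[Theorem 4]{Eys}. Jean \cite{Jean} treated variations on open curves. A finer conjecture \cite[Conjecture 4.5.2]{Eys} asks for mixed Hodge structures, and in the pure case for a polarized Hodge--Lefschetz structure, on the reduced cohomology itself.

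In this article we determine the structure in the pure case without discarding the torsion. No von Neumann dimension is used, so the covering need not be Galois. We then find out how much of this extends to the mixed case.

\vskip 0.3cm

Let $\HH$ be the complexification of a local system of real Hilbert spaces on $X$ with isometric monodromy. Any unitary local system $\HH_0$ is a summand of one of these, namely $\HH_0\oplus\overline{\HH_0}$. Let $\N$ be the von Neumann algebra of bounded flat endomorphisms of $\HH$. A covering $\pi:\wt X\to X$ gives the example $\HH_x=l_2(\pi^{-1}(x))$, and $\N=\Ng$ if it is Galois. For a mixed Hodge module $\MM$ with perverse sheaf $P$ and filtered right $\D$-module $(\M,F)$, put
$$H^k(\MM)=H^k(X,P\otimes\HH)\cong H^k\big(X,DR(\M\otimes_{\cO}\E)\big),$$
where $\E$ is the sheaf of holomorphic sections of $\HH$. This is an object of Farber's category $E(\N)$. We write $T^k(\MM)$ for its torsion part, $\bar H^k(\MM)=H^k(\MM)/T^k(\MM)$ for the reduced cohomology, and $\dagger$ for complex conjugation. The subspace $F^p$ is the image of the hypercohomology of $F_{-p}DR$.

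\begin{theoi}\label{thm1}
Let $X$ be a compact K\"ahler manifold and $\MM$ a polarized Hodge module of weight $w$ on $X$. For every $\HH$ the following hold.
\begin{enumerate}
\item The maps $H^k(X,F_pDR(\M\otimes\E))\to H^k(\MM)$ are injective. That is, the unreduced Hodge to De Rham spectral sequence degenerates at $E_1$.
\item There is a decomposition in $E(\N)$
$$H^k(\MM)=H^k_+\oplus H^k_-,\qquad H^k_+=\bigoplus_{p+q=w+k}H^{p,q},\qquad H^k_-=\bigoplus_{p+q=w+k-1}H^{p,q},$$
with $(H^{p,q})^\dagger=H^{q,p}$, $F^p=\bigoplus_{r\ge p}H^{r,s}$ and $H^k_-\subset T^k(\MM)$.
\item $T^k(\MM)=0$ if and only if $H^k_-=H^{1-k}_-=0$. In particular all the $H^k(\MM)$ are pure of weight $w+k$ if and only if they are all Hausdorff.
\item The images of the $F^p$ in $\bar H^k(\MM)$ are closed and define a Hodge structure of weight $w+k$. For every K\"ahler class, $\bigoplus_k\bar H^k(\MM)$ is a polarized Hodge--Lefschetz structure: the maps $L^k:\bar H^{-k}(\MM)\to\bar H^k(\MM)$ are bijective, and the Hodge--Riemann forms define the topology of the primitive subspaces.
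\end{enumerate}
\end{theoi}

The subobject $H^k_+=\sum_pF^p\cap(F^{w+k-p})^\dagger$ is canonical, and so is the quotient $H^k_-(\MM)=H^k(\MM)/H^k_+$. Part (4) contains the pure case of \cite[Conjecture 4.5.2]{Eys}, which was stated for Galois coverings of projective manifolds.

Mixed Hodge modules are assumed to be graded polarizable, and $W_{j+k}H^k(\MM)$ denotes the image of $H^k(W_j\MM)$.

\begin{theoi}\label{thm2}
Let $\MM$ be a mixed Hodge module on a compact K\"ahler manifold. Let $\tau$ be a Serre subcategory of the category of $\N$-modules, stable under conjugation. The following are equivalent:
\begin{itemize}
\item[(a)] $\tau$ contains $H^k_-(\Gr^W_j\MM)$ for all $j,k$;
\item[(b)] $H^k(W_b\MM/W_a\MM)$ is a mixed Hodge structure modulo $\tau$, for all $k$ and $a<b$.
\end{itemize}
When they hold, the spectral sequences of $F$ and $W$ degenerate modulo $\tau$, at $E_1$ and $E_2$ respectively.
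\end{theoi}

\begin{coroi}\label{cor3}
For a Galois covering, \cite[Conjecture 3]{Eys} holds: $\Ug\otimes_{\Ng}H^k(\MM)$ is a mixed Hodge structure. If $\MM$ is pure, then moreover
$$H^k(\MM)\cong\bigoplus_pH^k_2(\wt X,\Gr^F_pDR(\M))\quad\text{in }E_f(\Gamma).$$
So the topological and the coherent sides have the same Novikov--Shubin invariants.
\end{coroi}

Each of three natural strengthenings of the mixed statement is false. On reduced cohomology, $W$ and $F$ stand for the closures of the induced filtrations.

\begin{theoi}\label{thm4}\
\begin{enumerate}
\item Theorem \ref{thm1}(1) fails for a variation of mixed Hodge structure with two consecutive weights on an elliptic curve, with the universal covering.
\item There are a smooth projective surface $X$, a complement $j:U\to X$ of a simple normal crossing divisor, and a $\Z^2$-covering of $X$, such that $F^2+(F^2)^\dagger$ is a proper subspace of $\Gr^W_3\bar H^0(Rj_*\Q_U[2])$.
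\item There are a connected non-Galois covering of a curve of genus two and a variation of mixed Hodge structure $\V$ of weights $0,1$, such that in $\bar H^0(\V[1])$ one has $W_0=0$ and $W_1\cap F^1\cap(F^1)^\dagger\neq0$.
\end{enumerate}
\end{theoi}

By (2), the mixed part of \cite[Conjecture 4.5.2]{Eys} is false in the abelian category $E_f(\Gamma)$, already in Dingoyan's setting. Accordingly, opposedness in \cite[Lemma 3.4.2]{Eys} has to be read as ``zero intersection and dense sum''. By (3), even this weak opposedness fails for non-Galois coverings.

When $\HH$ has finite rank, Theorem \ref{thm1} is due to Saito \cite{Sai88} in the projective case and to Mochizuki \cite{Moc} in the K\"ahler case; see also \cite{SZ,Sai22}. In the K\"ahler case it rests on the equality of Saito's Hodge filtration with the one defined by $L_2$ forms. This equality was announced by Kashiwara and Kawai \cite{KK86} and proved in \cite{Moc}. We need it with Hilbert coefficients, and we derive it from the unfiltered theorem of \cite{CKS,KK87}. The idea of studying the complex of $\D$-modules induced by the $L_2$ complex through local vanishing theorems is due to Bressler, Saito and Youssin \cite{BSY}, who took such vanishing as a hypothesis. For constant coefficients, Fr\"olicher inequalities on coverings and an $L_2$ $\partial\bar\partial$-lemma under a spectral gap assumption are proved in \cite{BP} and \cite{Pio}.

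\vskip 0.2cm

The first section sets up cohomology with Hilbert coefficients and lists what we use from Saito's theory. The second computes the unreduced $L_2$ cohomology of a complete K\"ahler manifold. The third compares the two Hodge filtrations in the normal crossing case. The fourth proves Theorem \ref{thm1}, and the fifth deals with mixed Hodge modules. Tate twists and powers of $2\pi i$ are mostly omitted.

\section{Cohomology with Hilbert coefficients}

\subsection{The Betti side}\label{betti}

The objects of $E(\N)$ are the quotients $A/u(A')$, where $u:A'\to A$ is a bounded morphism of Hilbert $\N$-modules. Its morphisms are the maps induced by bounded $\N$-linear operators. It is an abelian category, and bijective morphisms are isomorphisms \cite{Far}. The torsion part of $A/u(A')$ is $\overline{u(A')}/u(A')$.

Let $X$ be compact and connected, with universal covering $X^u$ and fundamental group $G$. Let $\sH$ be the fibre of $\HH$. For a constructible complex $P$, simplicial cochains represent $R\Gamma_c(X^u,P_\C)$ by a bounded complex $C(P)$ of free $\C G$-modules of finite rank, functorial up to homotopy. The complex of Hilbert $\N$-modules $C(P)\otimes_{\C G}\sH$ computes $H^\bullet(X,P\otimes\HH)$. This defines the structure of object of $E(\N)$, compatibly with morphisms in the derived category and with proper direct images, as in \cite[\S4.1]{Eys}.

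\subsection{The De Rham side}

The sheaf $\E$ is a left $\D_X$-module, and we give it the trivial filtration. For Galois coverings the next lemma is in \cite{CD,Eys00} and \cite[Proposition 2.4.2]{Eys}.

\begin{lem}\label{coeff}\
\begin{enumerate}
\item $\E$ is flat over $\cO_X$.
\item If $f:Y\to X$ is proper and $\mathcal F$ is coherent, then $Rf_*\mathcal F\otimes\E\cong Rf_*(\mathcal F\otimes\E_Y)$, where $\E_Y$ is attached to $f^{-1}\HH$.
\item If $\M$ is holonomic, $DR(\M)\otimes_\C\HH\to DR(\M\otimes\E)$ is a quasi-isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
On a small ball $B$ we have $\E(B)=\cO(B)\hot\sH$. The functor $\hot\sH$ is exact on nuclear Fr\'echet spaces. It therefore commutes with the cohomology of a complex of such spaces when that cohomology is Hausdorff. Applied to free resolutions of coherent sheaves, this gives (1). It also shows that on small Stein open sets $\mathcal F\otimes\E$ is acyclic, with sections $\mathcal F(\cdot)\hot\sH$. For (2), apply it to a \v Cech complex of $\mathcal F$ on $f^{-1}(B)$, whose cohomology is Hausdorff by Grauert's theorem. For (3), apply it to $\Gamma(B,F_pDR(\M))$, for a local good filtration and $p\gg0$; this complex has finite dimensional cohomology.
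\end{proof}

A module with a good filtration has a filtered Spencer resolution built from modules $\mathcal F\otimes\D$ with $\mathcal F$ coherent. Hence (2) gives, for $f$ proper,
\begin{equation}\label{proj}
R\Gamma\big(X,F_pDR(f_+\M\otimes\E)\big)\cong R\Gamma\big(Y,F_pDR(\M\otimes\E_Y)\big),
\end{equation}
compatibly with (3). From now on we omit $f^{-1}$ in front of $\HH$.

\subsection{Results on Hodge modules}\label{saito}

We treat filtered $\D$-modules as graded modules over the Rees algebra, and work in the derived category of the latter. A \emph{Hodge morphism} is a pair of morphisms, one in this category and one of rational constructible complexes, which correspond under $DR$. It induces real filtered morphisms in $E(\N)$ on the groups $H^k$. We use the following theorems of Saito.

\begin{itemize}
\item[(S1)] Polarizable Hodge modules of a given weight form a semisimple category. A polarized one is an orthogonal sum of modules with irreducible strict support. Those with strict support $Z$ are the unique extensions of the polarized variations with quasi-unipotent local monodromy on smooth Zariski open subsets of $Z$. A polarization identifies $(\M,F)$ with its filtered dual, up to a shift of $F$. See \cite[\S\S5.1--5.2]{Sai88} and \cite[Theorem 3.21]{Sai90}.
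\item[(S2)] Let $g$ be projective, $\ell$ a relatively ample class and $\MM$ polarized of weight $w$. Then $g_+(\M,F)$ is strict, $\cH^ig_*\MM$ is pure of weight $w+i$, the maps $\ell^i:\cH^{-i}g_*\MM\to\cH^ig_*\MM$ are isomorphisms, and the primitive parts are polarized by the induced pairings \cite[Th\'eor\`eme 5.3.1]{Sai88}. There is a Hodge isomorphism $g_*\MM\cong\bigoplus_i\cH^ig_*\MM[-i]$, because Deligne's canonical splitting \cite{Del94} commutes with $t$-exact functors; see \cite[\S1.1]{Sai22}.
\item[(S3)] Let $\Psi$ be the unipotent nearby cycles of a polarized Hodge module, with the monodromy filtration $W$ of the nilpotent operator $N$. The $N$-primitive parts of $\Gr^W\Psi$ are polarized Hodge modules. Nearby cycles commute with a projective direct image $g_*$. The spectral sequence of Hodge modules $\cH^ig_*\Gr_j^W\Psi\Rightarrow\cH^ig_*\Psi$ degenerates at $E_2$ and abuts to the monodromy filtration. See \cite[\S5.2, Proposition 5.3.4]{Sai88} and \cite[Theorem 2.14]{Sai90}.
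\end{itemize}

\section{Analytic Hodge theory without closed range}

\subsection{The $L_2$ De Rham complex of a complete K\"ahler manifold}\label{kahler}

Let $U$ be a complete K\"ahler manifold and $(\V,F,S)$ a polarized real variation of Hodge structure of weight $m$ on $U$. Following Deligne, an $(r,s)$-form with values in $\V^{p,q}\otimes\HH$ is given the type $(p+r,q+s)$. The connection splits as $D=D'+D''$, of types $(1,0)$ and $(0,1)$. Here $D''=\bar\partial+\theta$, where $\theta$ is the Higgs field. The K\"ahler identities \cite[\S2]{Zuc} give
$$D'D'^*+D'^*D'=D''D''^*+D''^*D''=:\Box,$$
and all other anticommutators of these four operators vanish.

Locally $\V\otimes\HH$ is a Hilbert sum of copies of $\V$. So the local elliptic estimates hold as usual, and by completeness $\Box$ is essentially self-adjoint. Put $R=\Box^{1/2}$. The four operators commute with the functions of $R$ and map $\Dom R^{j+1}$ boundedly to $\Dom R^j$. This extends by duality to negative $j$, and on $L_2$ forms it gives their action in the sense of distributions.

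Let $K$ be the complex of $L_2$ forms $u$ with $Du\in L_2$, with the graph norm. Let $F^pK$ consist of those whose components have first index at least $p$. On the orthogonal complement of $\Harm=\ker\Box$, write $D'=Re'$ and $D''=Re''$. The operators $e',e''$ are bounded and commute with $R$. Together with their adjoints they satisfy the relations above, with $\Box$ replaced by $1$. These are the relations of a Clifford algebra, so
\begin{equation}\label{square}
L_2=\Harm\oplus A\oplus e'A\oplus e''A\oplus e'e''A,\qquad A=\ker e'^*\cap\ker e''^*.
\end{equation}
The sum is orthogonal, $A$ is bigraded and stable under the functions of $R$, and the last three summands are isometric to $A$. This is the decomposition into dots and squares of \cite{DGMS}, except that $R$ need not be invertible. Put $A_1=A\cap\Dom R$, and let $A^j$ be the part of $A$ made of $j$-forms.

\begin{prop}\label{analytic}
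The maps $H^j(F^pK)\to H^j(K)$ are injective, and
$$H^j(K)=\Harm^j\ \oplus\ e'e''\big(A^{j-2}/RA_1^{j-2}\big)\ \oplus\ (e'+e'')\big(A^{j-1}/RA_1^{j-1}\big).$$
The last two summands form the torsion. For $a$ of type $(p,q)$, give the class of $e'e''a$ the type $(p+1,q+1)$ and the class of $(e'+e'')a$ the type $(p,q)$. This bigrading splits $F$, and conjugation exchanges its indices. The first two summands have weight $m+j$, and the third has weight $m+j-1$.
\end{prop}

\begin{proof}
For $a,b,c,d\in A$ we have
$$D(a+e'b+e''c+e'e''d)=(e'+e'')Ra+e'e''R(c-b).$$
This lies in $L_2$ if and only if $a$ and $c-b$ lie in $A_1$. Since $R$ is injective with dense range on $A$, we obtain the cohomology and its torsion.

The filtered complex $K$ is the sum of $\Harm$ and of the subcomplexes in which $a,b,c,d$ have a fixed type $(p,q)$. On such a subcomplex, $F^p$ is everything, $F^{p+2}=0$, and $F^{p+1}$ is the complex $e'A_1^{p,q}\to e'e''A^{p,q}$. The cohomology of the latter is $e'e''(A^{p,q}/RA_1^{p,q})$. This proves the injectivity and describes $F$. Finally, conjugation preserves $A$ and exchanges $e'$ with $e''$.
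\end{proof}

\begin{exe}\label{plane}
For $U=\C$ and trivial coefficients, $A$ is the space of all $L_2$ functions. Thus $H^0(K)=0$, while $H^1(K)$ and $H^2(K)$ are nonzero torsion spaces of types $(0,0)$ and $(1,1)$.
\end{exe}

\section{The normal crossing case}

\subsection{The comparison theorem}

Let $Y$ be a compact K\"ahler manifold of dimension $n$, let $\Sigma$ be a simple normal crossing divisor, and put $U=Y\setminus\Sigma$. Near a point $x$ we use coordinates centred at $x$ in which $\Sigma=\{z_1\cdots z_l=0\}$. Give $U$ a K\"ahler metric $\omega_U$ of Poincar\'e type. It is complete, and both the smooth forms on $Y$ and the logarithmic vector fields are locally bounded for it.

Let $\V$ be a polarized rational variation of weight $m$ on $U$ with quasi-unipotent local monodromy. Let $\MM$ be its extension to $Y$, of weight $m+n$. Let $\A(\HH)$ be the complex of sheaves on $Y$ of forms $u$ with values in $\V\otimes\HH$ such that $u$ and $Du$ are locally $L_2$ on $Y$. The sheaves $F^p\A(\HH)$ are fine, with global sections $F^pK$. Put $\A=\A(\C)$. We use three known facts.

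\begin{itemize}
\item[(V1)] The Higgs field $\theta$ is bounded for $\omega_U$, by the Schwarz lemma for period maps \cite{Sch}. Hence parallel transport along a ray, from $-\log|z_i|=s$ to $-\log|z_i|=t$, has norm at most $(s/t+t/s)^c$ for a constant $c$.
\item[(V2)] $\A[n]$ is isomorphic to the intersection complex of $\V_\C$ \cite{CKS,KK87}.
\item[(V3)] Let $\cV$ be Deligne's extension with residue eigenvalues in $(-1,0]$, with its Hodge filtration. Then $\M=(\Omega^n\otimes\cV)\D$ and $F_p\M=\sum_i(\Omega^n\otimes F^{i-p-n}\cV)F_i\D$ \cite[\S3.10, Theorem 3.20]{Sai90}.
\end{itemize}

\begin{theo}\label{compare}
There are real isomorphisms $H^k(\MM)\cong H^{n+k}(K)$ in $E(\N)$, and compatible isomorphisms $H^k(Y,F_{-p}DR(\M\otimes\E))\cong H^{n+k}(F^pK)$.
\end{theo}

Consider the complex of right $\D$-modules $\I(\HH)=\A(\HH)\otimes_\cO\D[n]$, with
$$d(u\otimes Q)=Du\otimes Q+\sum_idz_i\wedge u\otimes\partial_iQ,\qquad F_p=\sum_iF^{i-p}\A(\HH)\otimes F_i\D.$$
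Its filtered De Rham complex is quasi-isomorphic to $\A(\HH)[n]$ \cite[\S2.2]{Sai88}. We will show that $\M\otimes\E$ is a filtered retract of $\I(\HH)$. Until \S\ref{retract} we take $\HH=\C$ and write $\I=\I(\C)$.

\subsection{Regularization}

Let $\B$ be the complex of sheaves of forms $u$ such that $u$ and $D''u$ are locally $L_2$ on $Y$, with differential $D''$. Taking leading components embeds $\Gr_F\A$ in $\B$. The inclusion is strict in general; compare \cite[Remark 5.1.6]{Eys}.

\begin{lem}\label{reg}
The inclusion $\Gr_F\A\subset\B$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
Let $\chi$ be an even Schwartz function with $\chi(0)=1$ and with Fourier transform supported in $[-\eps,\eps]$. The Fourier transform of $g(t)=(1-\chi(t))/t^2$ is supported there too. By finite propagation speed \cite{Che}, the bounded operators $\chi(R)$ and $h=D''^*g(R)$ enlarge supports by $O(\eps)$. This holds for $\omega_U$, hence also for a smooth metric on $Y$. We have
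$$1-\chi(R)=D''h+hD''=Dh+hD.$$
As $h$ has type $(0,-1)$, it preserves $\Dom D''$, each $F^pK$, and therefore $\Gr_FK$. The operator $\chi(R)$ maps $L_2$ into $\Dom R\subset\Gr_FK$.

Let $u\in\B_x$ satisfy $D''u\in\Gr_F\A_x$. After cutting off, we may assume that $u\in\Dom D''$ and that $D''u$ agrees near $x$ with some $v\in\Gr_FK$. For small $\eps$ we get $u=\chi(R)u+hv+D''hu$ near $x$. So $\B/\Gr_F\A$ is acyclic.
\end{proof}

\subsection{A local vanishing theorem}

The Koszul complex of $r$ commuting endomorphisms is placed in degrees $-r,\dots,0$.

\begin{lem}\label{depth}
For $J\subset\{1,\dots,l\}$, the complex $\Kos((z_j)_{j\in J};\B_x)$ has no cohomology in negative degrees.
\end{lem}

\begin{proof}
We may assume $J\neq\emptyset$. Let $u$ be a cocycle of negative degree. After rescaling the coordinates, it is defined near the closure of the unit polydisc $B$. Let $\omega_i$ be the complete hyperbolic metric on the $i$-th factor of $B\setminus\Sigma$. For $\kappa\ge1$ put
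$$\omega_B=\sum_{j\in J}\omega_j+\kappa\sum_{i\notin J}\omega_i,\qquad \nu=-2\sum_{i\notin J}\log(1-|z_i|^2).$$
Let $K_B$ be the $L_2$ complex of $D''$ on $B\setminus\Sigma$, for the metric $\omega_B$ and the weight $e^{-\nu}$.

We claim that for large $\kappa$ we have $H^k(K_B)=0$ when $k<|J|$. We use the method of Donnelly and Fefferman \cite{DF}. The function $\rho=-\sum_{j\in J}\log(-\log|z_j|^2)$ is a potential of $\sum_{j\in J}\omega_j$, and its gradient is bounded independently of $\kappa$. Also $0\le i\partial\bar\partial\nu\le(c/\kappa)\omega_B$. For the weight $e^{-\varphi}$, the Bochner--Kodaira identity bounds the Laplacian of $D''$ below by $[i\partial\bar\partial\varphi,\Lambda]$. Take $\varphi=\nu-\eps\rho$. On forms of degree $k<|J|$ this operator is at least $\eps(|J|-k)-c_1/\kappa$. Conjugating by $e^{\eps\rho/2}$ restores the weight $e^{-\nu}$ and changes $D''$ by $\frac\eps2\bar\partial\rho\wedge$. So compactly supported $k$-forms $v$ satisfy
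$$\|(D''+D''^*_\nu)v\|_\nu\ge\big(\sqrt{\eps-c_1/\kappa}-c_2\eps\big)\|v\|_\nu,$$
with $c_1,c_2$ independent of $\eps$ and $\kappa$. Choosing $\eps$ small and then $\kappa$ large makes the constant positive. Since $\omega_B$ is complete, the claim follows. Consequently $\Kos((z_j);K_B)$ has no cohomology in negative degrees.

It remains to cut off $u$, which we do as in \cite{And}. The Koszul complex of the $z_j$ on the smooth $(0,\bullet)$-forms on $\C^J$ is a differential graded algebra. Call its differential $\delta$ and its generators $\epsilon_j$. Away from the origin put $\sigma=\sum\bar z_j\epsilon_j/\sum|z_j|^2$. Then $\delta\sigma-1$ is nilpotent, and $\sigma'=\sigma(\delta\sigma)^{-1}$ satisfies $\delta\sigma'=1$. Let $\chi$ be a smooth function with small support, equal to $1$ near $0$. The cocycle $\gamma=1-\delta((1-\chi)\sigma')$ has degree zero, has small support, and equals $1$ near $0$.

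Now $\gamma u$ is a cocycle of $\Kos((z_j);K_B)$. Indeed it vanishes near $|z_j|=1$ for $j\in J$. Near $|z_i|=1$ for $i\notin J$, the metric contributes at most a factor $O((1-|z_i|)^{-2})$ to the $L_2$ density, and the weight compensates it. So $\gamma u$ is a coboundary, and so is its germ at $x$, which is $u$.
\end{proof}

\begin{prop}\label{negative}
$\cH^i(\Gr^F\I)=0$ for $i<0$.
\end{prop}

\begin{proof}
Let $G^\bullet=\B_x[\xi_1,\dots,\xi_n]$, with differential $d=D''+\sum\xi_idz_i\wedge$. The filtration by the degree in $\xi$ is finite on each $F$-graded piece. So Lemma \ref{reg} shows that $\Gr^F\I_x$ is quasi-isomorphic to $G^\bullet[n]$. Let $k$ be the least integer with $H^k(G^\bullet)\neq0$. We must show that $k\ge n$.

Put $(v_i,\eta_i)=(z_i\partial_i,z_i\xi_i)$ for $i\le l$, and $(v_i,\eta_i)=(\partial_i,\xi_i)$ for $i>l$. The contraction $\iota_i$ with $v_i$ is bounded, and
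$$d\iota_i+\iota_id=\eta_i+\theta(v_i).$$
The endomorphism $\theta(v_i)$ is bounded by (V1), so $\iota_i$ acts on $G^\bullet$. It is also nilpotent, so $\eta_i$ acts nilpotently on $H^\bullet(G^\bullet)$. Hence $H^{k-n}\Kos(\eta_1,\dots,\eta_n;G^\bullet)$, which is the common kernel of the $\eta_i$ on $H^k(G^\bullet)$, is nonzero.

The cone of a product is an extension of the cones of its factors. So this Koszul complex is a successive extension of the complexes
$$\Kos\big((z_j)_{j\in J},(\xi_i)_{i\notin J};G^\bullet\big)\simeq\Kos\big((z_j)_{j\in J};\B_x[(\xi_j)_{j\in J}]\big),\qquad J\subset\{1,\dots,l\}.$$
By Lemma \ref{depth} and the filtration by the degree in $\xi$, these have no cohomology in negative degrees. Therefore $k\ge n$.
\end{proof}

\subsection{A morphism from the Hodge module}

Since $F_p\I=0$ for $p\ll0$, Proposition \ref{negative} shows that $F_p\I$ has no cohomology in negative degrees, and that $\cH^0(F_p\I)$ injects into $\mathcal J=\cH^0(\I)$. These subsheaves filter $\mathcal J$, and truncation gives a morphism $(\mathcal J,F)\to(\I,F)$ in the derived category. To map $\M$ to $\mathcal J$ we have to rule out certain sections of $\mathcal J$ supported on $\Sigma$.

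For $I\subset\{1,\dots,l\}$, put $z_I=\prod_{i\in I}z_i$ and let $j_I$ be the inclusion of $\{z_I\neq0\}$.

\begin{lem}\label{moderate}
The map $\A[z_I^{-1}]_x\to(j_{I*}j_I^{-1}\A)_x$ is a quasi-isomorphism. The same holds for the differential $D+\sum_{i\in I}\alpha_idz_i/z_i$, where $\alpha_i\in\R$.
\end{lem}

\begin{proof}
Work on a small polydisc. For $i\in I$ put $y=-\log|z_i|$, and trivialize along the rays by parallel transport. Fix a test function $\chi(y)$ of integral one, and put
$$h_iu(y)=\int\chi(t)\int_t^y(\iota_{\partial_y}u)(s)\,ds\,dt,\qquad p_iu=\int\chi(t)\,(u-dy\wedge\iota_{\partial_y}u)(t)\,dt.$$
Then $h_i$ is a homotopy between $1$ and $p_i$. The sections of $\A[z_I^{-1}]$ are the forms which, together with their differential, become locally $L_2$ after multiplication by a power of $z_I$. By (V1), the norms vary at most exponentially in $y$, uniformly in the other variables. By the Cauchy--Schwarz inequality, $h_i$ and $p_i$ therefore preserve both complexes. The form $(\prod_{i\in I}p_i)u$ depends only on the restriction of $u$ to a region where $z_I$ is bounded away from zero. So $\prod p_i$ maps the larger complex into the smaller one, and it is a homotopy inverse of the inclusion.
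\end{proof}

\begin{lem}\label{notorsion}
Let $I,J\subset\{1,\dots,l\}$ be disjoint, with $J\neq\emptyset$. Put $Q_i=z_i$ for $i\in J$, $Q_i=z_i\partial_i-\alpha_i$ with $\alpha_i\in\R\setminus\Z$ for $i\in I$, and $Q_i=\partial_i$ otherwise. If $u\in\mathcal J_x$ and $uQ_i=0$ for all $i$, then $u=0$.
\end{lem}

\begin{proof}
As $\I$ has no cohomology in negative degrees, the space of such $u$ is
$$H^{-n}\Kos(Q_1,\dots,Q_n;\I_x)=H^{-n}\big(\I\otimes^L_\D(\D/\textstyle\sum\D Q_i)\big)_x.$$
The left module $\D/\sum\D Q_i$ is the top local cohomology of $z^\alpha\cO[z_I^{-1}]$ along $Z_J=\{z_j=0,\ j\in J\}$. It is resolved by the \v Cech complex of the $\cO$-flat modules $z^\alpha\cO[z_{I\cup J'}^{-1}]$, $J'\subset J$. So our space is $H^{|J|}$ of the total complex of the $z^\alpha\A[z_{I\cup J'}^{-1}]_x$, placed in \v Cech degree $|J'|$. By Lemma \ref{moderate} it equals
$$\cH^{|J|}\big(Rj_{I*}(L_\alpha\otimes j_I^{-1}R\Gamma_{Z_J}\A)\big)_x,$$
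where $L_\alpha$ is a local system of rank one. By (V2) and the cosupport condition for intersection complexes, $R\Gamma_{Z_J}\A$ is concentrated in degrees $>|J|$. So this group vanishes.
\end{proof}

\begin{prop}\label{phi}
There is a morphism $\phi:(\M,F)\to(\I,F)$ in the derived category such that $DR(\phi)$ is, over $U$, the inclusion of the holomorphic forms.
\end{prop}

\begin{proof}
By (V1), a section $u$ of $\Omega^n\otimes\cV$ is locally $L_2$. It is closed, and $u\otimes1$ is a cocycle of $\I$. For a logarithmic vector field $v$, the form $\iota_vu$ lies in $\A$, and $d(\iota_vu\otimes1)=u\otimes v-uv\otimes1$. Let $\D(\log\Sigma)$ be the algebra generated by $\cO$ and these vector fields. We obtain a morphism
$$\M_!:=(\Omega^n\otimes\cV)\otimes_{\D(\log\Sigma)}\D\longrightarrow\mathcal J.$$

Near $x$, $\cV$ is a successive extension of logarithmic connections of rank one with real residues. In one variable, $\D/(z\partial-\alpha)\D$ is simple for $\alpha\notin\Z$, and otherwise has the constituents $\D/z\D$ and $\D/\partial\D$. Taking external products, we see that $\M_{!,x}$ has finite length. Its simple constituents are of the form $\D_x/\sum Q_i\D_x$, with $Q_i$ as in Lemma \ref{notorsion} and $J$ possibly empty.

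The kernel of the surjection $\M_!\to\M$ is coherent and supported on $\Sigma$, so its constituents have $J\neq\emptyset$. By Lemma \ref{notorsion} it maps to zero in $\mathcal J$. The resulting map $\M\to\mathcal J$ is filtered by (V3). Compose it with $\mathcal J\to\I$.
\end{proof}

\subsection{The retraction}\label{retract}

We use the standard isomorphism of filtered bimodules $\D\otimes_\cO\E\cong\E\otimes_\cO\D$ which sends $1\otimes e$ to $e\otimes1$. Together with the multiplication $\A\otimes\E\to\A(\HH)$, it gives a filtered map $\I\otimes\E\to\I(\HH)$. Let $\phi_\HH:\M\otimes\E\to\I(\HH)$ be the composite of this map with $\phi\otimes\E$.

\begin{prop}\label{left}
$\phi_\HH$ has a left inverse in the filtered derived category.
\end{prop}

\begin{proof}
Let $\mathfrak{Db}^\bullet(\HH)$ be the complex of $\HH$-valued currents on $Y$, filtered by the holomorphic degree. The tensor product of left modules $\D\otimes_\cO\D$ has two commuting right $\D$-structures. Form the filtered De Rham complex
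$$\K(\HH)=\mathfrak{Db}^\bullet(\HH)\otimes_\cO(\D\otimes_\cO\D)[2n],\qquad\K=\K(\C).$$
The Dolbeault lemma, proved by convolution with the Cauchy kernel, holds for Hilbert-valued currents. So $\K$ is a filtered resolution of the dualizing bimodule $\Omega^n\otimes\D[n]$. Moreover $\K\otimes\E\to\K(\HH)$, with the tensor product taken for the first structure, is a filtered quasi-isomorphism.

For $u\in\A(\HH)$ and $v\in\A$, the form $S(u\wedge v)$ is integrable against test forms on $Y$, so it is a current. The Leibniz rule holds across $\Sigma$, because the complete metric $\omega_U$ admits exhausting cut-off functions with uniformly bounded gradient. Thus
$$(u\otimes Q)\otimes(v\otimes Q')\mapsto S(u\wedge v)\otimes Q\otimes Q'$$
defines a morphism of complexes $\I(\HH)\otimes_\C\I\to\K(\HH)$. It is linear for both structures, and filtered once $F$ is shifted by $m$. By adjunction and composition with $\phi$ we get
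$$r_\HH:\I(\HH)\to R\mathcal Hom_\D(\M,\K(\HH))\cong R\mathcal Hom_\D(\M,\K)\otimes\E=\mathbb D\M\otimes\E.$$
Here $\mathbb D\M$ is the filtered dual, with that shift. The isomorphism holds because $(\M,F)$ locally has a finite filtered free resolution and $\E$ is flat.

The restriction of the pairing to $(\I\otimes\E)\otimes_\C\I$ is the scalar pairing tensored with $\E$. Hence $r_\HH\phi_\HH=(r_\C\phi)\otimes\E$. By (S1), $\mathbb D\M$ is a single filtered module, and the polarization is a filtered isomorphism $\M\to\mathbb D\M$. Over $U$, the map $r_\C\phi$ is the one induced by $S$, so it is a nonzero constant multiple of the polarization. The same then holds on $Y$, since $\mathbb D\M$ has no submodule supported on $\Sigma$. Therefore $r_\HH\phi_\HH$ is a filtered isomorphism.
\end{proof}

\begin{lem}\label{baire}
$\A\otimes_\C\HH\to\A(\HH)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
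Write $\A_x=\varinjlim K_a$, where the $K_a$ are the Hilbert complexes of $L_2$ forms on a sequence of shrinking polydiscs. Then $\A(\HH)_x=\varinjlim K_a\hot\sH$, with Hilbert tensor products. By (V2), a finite dimensional graded space of cocycles maps quasi-isomorphically to $\A_x$. Replace $K_a$ by the cone of this map. It then suffices to show that $\varinjlim K_a\hot\sH$ is acyclic when $\varinjlim K_a$ is.

The space $Z_a$ of cocycles is the union over $b$ of the images of the Hilbert spaces $\{(z,y)\in Z_a\times K_b:z=dy\text{ in }K_b\}$. By Baire's theorem and the open mapping theorem, one of them maps onto $Z_a$. So there is a bounded operator $h:Z_a\to K_b$ such that $dh$ is the restriction map. The operator $h\hot1$ provides primitives for the cocycles of $K_a\hot\sH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
By (V2), $DR(\phi)$ is a morphism of intersection complexes extending the identity of $\V_\C$. So it is an isomorphism, and it is real by uniqueness. By Lemmas \ref{coeff} and \ref{baire}, $\phi_\HH$ induces real bijections $H^k(\MM)\to H^{n+k}(K)$. Represent $DR(\phi)$ by an equivariant chain map $C(P)\to\Gamma_c(Y^u,\A)[n]$. Tensored with $\sH$, it gives a bounded chain map to $K[n]$. So these bijections are isomorphisms in $E(\N)$.

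The left inverse of Proposition \ref{left} induces surjections from $H^{n+k}(F^pK)$ to $H^k(Y,F_{-p}DR(\M\otimes\E))$. It is bijective on $H^{n+k}(K)$, which contains $H^{n+k}(F^pK)$ by Proposition \ref{analytic}. So these surjections are bijective.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Degeneration and decomposition}\label{decomp}

By (S1) we may assume that $\MM$ has strict support $Z$. Take an embedded resolution of $Z$ by blow-ups with smooth centres. It gives a compact K\"ahler manifold $Y$ and a projective map $f:Y\to X$, bimeromorphic onto $Z$. We may assume that the generic variation of $\MM$ is defined outside a simple normal crossing divisor of $Y$. Let $\MM_Y$ be its extension to $Y$. By (S1) and (S2) there are Hodge morphisms
$$\MM\longrightarrow f_*\MM_Y\longrightarrow\MM$$
whose composite is the identity.

Parts (1) and (2) hold for $\MM_Y$, by Theorem \ref{compare} and Proposition \ref{analytic}. By \eqref{proj}, part (1) passes to the retract $\MM$. Moreover $H^k(\MM)$ is the image of a real filtered idempotent $e$ of the object $H^k(\MM_Y)=H_+\oplus H_-$ of $E(\N)$.

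For $p+q=w+k$ we have $H^{p,q}=F^p\cap(F^q)^\dagger$, so $e$ preserves these subobjects. It induces a real filtered, hence bigraded, idempotent $e_-$ of $H^k(\MM_Y)/H_+\cong H_-$. The restriction of $e$ to $e_-H_-$ is a real filtered section of $H^k(\MM)\to e_-H_-$, and the kernel of this last map is $eH_+$. Therefore the subobjects $eH^{p,q}$ for $p+q=w+k$, and $e(e_-H^{p,q})$ for $p+q=w+k-1$, decompose $H^k(\MM)$ as in (2). The latter are torsion, because $e$ preserves the torsion.

Likewise $\bar H^k(\MM)$ is the image of a bounded real bigraded idempotent of $\Harm^{n+k}$. This proves the first sentence of (4). The Verdier pairing on $\bar H^\bullet(\MM)$ is the restriction of $\int S(\cdot\wedge\cdot)$, up to the conventional sign. Indeed a pairing of intersection complexes is determined by its generic restriction. In particular it is compatible with the Hodge types.

\subsection{The defect of purity}

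We prove (3). Represent $P\to Rf_*P_Y$ by an equivariant chain map $C(P)\to\Gamma_c(Y\times_XX^u,\A)[n]$. It gives a bounded chain map $\iota:C\to K[n]$, where $C=C(P)\otimes_{\C G}\sH$. Put
$$b(x,y)=\int S(\iota x\wedge\iota y),$$
where $\sH$ is paired with itself by the complexified real inner product. With the usual signs, $b$ is a chain map from $C$ to its continuous dual $C^*$.

This map is obtained by tensoring $\sH$ with a map $b_0:C(P)\to\mathrm{Hom}_{\C G}(C(P),\C G)$. Tensored instead with the module of all functions on $G$, $b_0$ becomes the Verdier duality isomorphism $R\Gamma(X^u,P_\C)\to\mathrm{Hom}_\C(R\Gamma_c(X^u,P_\C),\C)$. That map is the linear dual of the $\C G$-transpose of $b_0$. So the transpose is a quasi-isomorphism of bounded free complexes. Hence $b_0$ and $b$ are homotopy equivalences.

An operator has closed range if and only if its transpose does. Thus $T^k(\MM)=0$ if and only if $T^{1-k}(\MM)=0$. This gives one implication of (3).

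Conversely, assume $H^k_-=H^{1-k}_-=0$. By Proposition \ref{analytic}, $\iota$ maps $\overline{dC^{k-1}}$ and $\overline{dC^{-k}}$ into $e'e''A+D(K)$. So for $z\in\overline{dC^{-k}}$, the component of $\iota z$ in $e'A$ is $e'Ra(z)$ for a unique $a(z)\in A_1$. The map $a$ is bounded, by the closed graph theorem. Up to sign, $a(dy)$ is the component of $\iota y$ in $A$.

Let $x\in\overline{dC^{k-1}}$, and write $\iota x=\beta+D\gamma$ with $\beta\in e'e''A$ and $\gamma\in K$. By Stokes' formula, $e'e''A$ pairs trivially with all the summands of \eqref{square} other than $A$. Hence for $y\in C^{-k}$,
$$b(x,y)=\pm\int S(\beta\wedge a(dy))\pm\int S(\gamma\wedge\iota dy).$$
This is a bounded linear function of $dy$, so $b(x,\cdot)$ is a coboundary in $C^*$. Therefore $x$ is a coboundary, and $T^k(\MM)=0$.

\subsection{The Lefschetz theorem}

\begin{defi}
Let $V=\bigoplus V^k$ be a finite sum of Hilbert spaces, with real Hodge decompositions of weight $w+k$ into closed subspaces. Let $L$ be a bounded real operator of degree $2$ and type $(1,1)$. Let $S$ be a bounded real pairing of $V^{-k}$ with $V^k$, graded $(-1)^w$-symmetric and compatible with $L$ and with the types. We say that $(V,L,S)$ is \emph{polarized} if for all $k\ge0$:
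\begin{itemize}
\item $L^k:V^{-k}\to V^k$ is bijective;
\item on $V^{-k}\cap\ker L^{k+1}$, the hermitian form $\pm S(x,L^k\mathsf Cx^\dagger)$ is positive and defines the topology.
\end{itemize}
Here $\mathsf C$ is the Weil operator and the sign is that of \cite[Th\'eor\`eme 5.3.1]{Sai88}.
\end{defi}

There is an analogous notion for two gradings and two commuting operators $L_1,L_2$ \cite[\S4]{GN}. The Lefschetz decomposition is topological, so $SL_2$, or $SL_2\times SL_2$, acts by bounded operators. Being polarized then means that $S$, twisted by $\mathsf C$ and by the Weyl element, is a Hilbert inner product defining the topology. We need three facts.

\begin{itemize}
\item[(L1)] Being polarized is an open condition on $(L,S)$ in the norm topology. Indeed the kernel of a surjective operator varies continuously.
\item[(L2)] If $(V,L_1,L_2,S)$ is polarized, so is $(V,L_1+L_2,S)$. One restricts to the diagonal $SL_2$.
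\item[(L3)] Let $(V,L_1,L_2,S)$ be polarized. Let $d$ be a bounded morphism of Hodge structures of bidegree $(1,1)$ with $d^2=0$, commuting with $L_1,L_2$ and self-adjoint for $S$ up to sign. Then $\ker d\cap\ker d^*$ is a polarized substructure.
\end{itemize}

Fact (L3) is the lemma of Saito and Deligne \cite[Proposition 4.2.2]{Sai88}, \cite[\S4]{GN}, whose proof does not use finite dimension. Under conjugation, $d$ is a highest weight vector of a representation $\C^2\otimes\C^2$. Its adjoint $d^*$ is, up to sign, its conjugate by the Weyl element. The anticommutator is an equivariant map on $\mathrm{Sym}^2(\C^2\otimes\C^2)=(\mathrm{Sym}^2\C^2\otimes\mathrm{Sym}^2\C^2)\oplus\C$, and it vanishes on the first summand because $d^2=0$. So $dd^*+d^*d$ commutes with $SL_2\times SL_2$, which gives (L3).

Say that a class $\omega$ \emph{polarizes} $\MM$ if $(\bar H^\bullet(\MM),\omega,S)$ is polarized. By \eqref{proj}, this is unaffected by closed embeddings. We will descend the property along blow-ups, as Saito does in \cite[\S2.2]{Sai22}. His argument uses the monodromy filtration of a nef class, which behaves badly when ranges are not closed. We use the deformation to the normal cone instead.

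\begin{lem}\label{hlsnc}
In the normal crossing case, every K\"ahler class polarizes $\MM$.
\end{lem}

\begin{proof}
Let $\omega$ be a K\"ahler form, and let the $s_j$ be sections of small norm defining the components of $\Sigma$. Take $\omega_U=\omega-\eps\sum_j i\partial\bar\partial\log(-\log|s_j|^2)$ with $\eps$ small. Then $\omega_U-\omega$ is the differential of a bounded form, so $\omega_U$ and $\omega$ act in the same way on $H^\bullet(K)$. The operators $L$ and $\Lambda$ of $\omega_U$ preserve $\Harm$. On primitive harmonic forms, the Hodge--Riemann form is a positive multiple of the squared $L_2$ norm.
\end{proof}

\begin{lem}\label{perturb}
Let $g:\mathcal X\to X$ be a projective map of compact K\"ahler manifolds, $\ell$ a relatively ample class, and $\MM_1$ a polarized Hodge module on $\mathcal X$. Assume that the K\"ahler class $\omega$ polarizes all polarized Hodge modules supported in $g(\mathrm{Supp}\,\MM_1)$. Then $g^*\omega+\eps\ell$ polarizes $\MM_1$ for all small $\eps>0$.
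\end{lem}

\begin{proof}
By (S2), $\bar H^\bullet(\MM_1)=\bigoplus_iV_i$ with $V_i=\bar H^{\bullet-i}(\cH^ig_*\MM_1)$, and $\omega$ preserves each $V_i$. Negative Ext groups of perverse sheaves vanish. Hence $\ell V_i\subset\bigoplus_{j\le i+2}V_j$, and $S(V_i,V_j)=0$ for $i+j<0$. Let $\ell_0$ be the part of $\ell$ with $j=i+2$, and $S_0$ the part of $S$ with $i+j=0$.

By (S2) and the assumption, $(\bigoplus V_i,\omega,\ell_0,S_0)$ is polarized. By (L2), so is $(\bigoplus V_i,\omega+\ell_0,S_0)$. The signs agree because $\binom{i+j}2=\binom i2+\binom j2+ij$. Now transport $(g^*\omega+\eps\ell,S)$ by the automorphism equal to $\eps^{i/2}$ on $V_i$. The result tends in norm to $(\omega+\ell_0,S_0)$ as $\eps\to0$, and (L1) applies.
\end{proof}

\begin{lem}\label{descent}
Let $\MM$ have strict support $Z\subset X$, and assume Theorem \ref{thm1}(4) for supports of dimension $<\dim Z$. Let $X'\to X$ be the blow-up of a submanifold $\Xi\not\supset Z$. Let $\MM'$ be the extension of the generic variation of $\MM$ to the strict transform of $Z$. If every K\"ahler class of $X'$ polarizes $\MM'$, then every K\"ahler class $\omega$ of $X$ polarizes $\MM$.
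\end{lem}

\begin{proof}
Let $\mathcal X$ be the blow-up of $X\times\mathbb P^1$ along $\Xi\times\{0\}$, with its projections $g$ to $X$ and $t$ to $\mathbb P^1$. The fibre $t^{-1}(0)$ is the union of $X'$ and the exceptional divisor. Let $\ell$ be a large multiple of the class of $t^{-1}(\infty)$ minus the class of the exceptional divisor. It is $g$-ample, and it vanishes on $t^{-1}(\C^*)$.

Extend the generic variation of $\MM\boxtimes\Q[1]$ to the strict transform of $Z\times\mathbb P^1$. Let $\Psi$ be the unipotent nearby cycles of this module at $t=0$, with the monodromy filtration $W$ centred at $0$. Write $W_j$ and $\Gr_j$ for $W_j\Psi$ and $\Gr^W_j\Psi$. By (S3), $g_*\Psi=\MM$, with its polarization and with $N=0$. The class $\ell$ acts by zero on $\Psi$, since it vanishes on $t^{-1}(\C^*)$.

The primitive parts of the $\Gr_j$ are sums of $\MM'$ and of modules supported over $Z\cap\Xi$. By the assumptions and Lemma \ref{perturb}, the K\"ahler class $L=g^*\omega+\eps\ell$ polarizes all of them when $\eps$ is small. So $V=\bigoplus_jV_j$, where $V_j=\bar H^\bullet(\Gr_j)$, is polarized by $(L,N)$. The connecting morphisms $\Gr_j\to\Gr_{j-1}[1]$ define an operator $d$ on $V$. Since $(\Psi,W)$ is self-dual, $d$ satisfies the assumptions of (L3).

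We compute the cohomology of $d$. As $\bar H$ is additive but not exact, we first split everything at the level of sheaves. By (S3), the complex $(\cH^ig_*\Gr_j,d_1)$ has cohomology $\MM$ at $i=j=0$ and is exact elsewhere. Hence $\cH^ig_*W_j=\ker d_1\subset\cH^ig_*\Gr_j$ for $j\le0$. By (S1) and (S2) we can project $g_*\Gr_j$ onto the sum of the shifts of these kernels. The composite with $g_*W_j\to g_*\Gr_j$ is an isomorphism. So for $j\le0$, the complex $g_*W_j$ is the sum of its shifted cohomology modules, and the triangle
$$g_*W_j\to g_*\Gr_j\to g_*W_{j-1}[1]$$
splits. Next choose a lift of $\MM$ to $\cH^0g_*W_0$, and complements $\MM^i$ of $\ker d_1$ in $\cH^ig_*\Gr_1$. They give a Hodge isomorphism
$$\MM\oplus\bigoplus_i\MM^i[-i-1]\cong g_*W_0.$$
Its first component is a section of $g_*W_0\to g_*\Psi$. Its second component factors through $g_*\Gr_1[-1]$, which maps to zero in $g_*\Psi$.

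Applying $\bar H$, we find that $(V,d)$ is exact at $V_j$ for $j<0$. We also find that $V_0\cap\ker d=\bar H^\bullet(W_0)$, and that $W_0\to\Psi$ induces an isomorphism
$$(V_0\cap\ker d)/dV_1\cong\bar H^\bullet(\Psi)=\bar H^\bullet(\MM).$$
In particular $dV_1$ is closed. This is an isomorphism of Hodge structures, since its inverse comes from a Hodge morphism. It takes $L$ to $\omega$. It respects the pairings, because the pairings of $\Psi$ and of $\Gr_0$ agree on $W_0$.

By (L3), $\ker d\cap\ker d^*$ is polarized. Its part in $V_{-2}$ is zero, so its part in $V_0$ is $N$-primitive and is polarized by $L$. That part is $\bar H^\bullet(\MM)$.
\end{proof}

Part (4) now follows by induction on the dimension of the support. Lemma \ref{hlsnc} applies at the top of the embedded resolution of \S\ref{decomp}, and Lemma \ref{descent} applies to each of its blow-ups. Theorem \ref{thm1} is proved.

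\section{Mixed Hodge modules}

\subsection{Proof of Theorem \ref{thm2} and Corollary \ref{cor3}}

By Theorem \ref{thm1}(2), $H^k(\Gr_j^W\MM)$ is pure of weight $j+k$ modulo $\tau$ if and only if $H^k_-(\Gr^W_j\MM)\in\tau$. So (b) implies (a).

Assume (a), and filter $R\Gamma(X,DR(\M\otimes\E))$ by $W$ and $F$. Since $\E$ is flat, its $\Gr^W_j$ is the filtered complex attached to $\Gr_j^W\MM$. By Theorem \ref{thm1} that complex is strict, and modulo $\tau$ its $k$-th cohomology is pure of weight $j+k$. The spectral sequence of $W$ comes from the perverse sheaf, so it is real. We thus have a mixed Hodge complex modulo $\tau$. As in \cite{Din}, we apply Deligne's theorem \cite[8.1.9]{Del74}, whose proof is valid in any abelian category. It gives the mixed Hodge structure and the two degenerations. The same applies to $W_b\MM/W_a\MM$, which proves Theorem \ref{thm2}.

It follows that, modulo $\tau$, $\Gr_F^p\Gr^W_{j+k}H^k(\MM)$ is a subquotient of the coherent hypercohomology $H^k(X,\Gr^F_{-p}DR(\Gr^W_j\M)\otimes\E)$. This gives the usual restrictions on Hodge types.

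For a Galois covering, $\Ug\otimes_{\Ng}$ is exact, preserves the dimension, and kills the torsion objects of $E_f(\Gamma)$; see \cite[Chapter 8]{Luc} and \cite[\S3.4]{Eys}. So its kernel $\tau$ satisfies (a), which gives the first assertion of Corollary \ref{cor3}. The cohomology sequences of the $F_pDR(\M)$ lie in $E_f(\Gamma)$ by \cite[\S\S4.2, 4.4]{Eys}. The second assertion therefore follows from Theorem \ref{thm1}(1) and (2).

\subsection{Proof of Theorem \ref{thm4}(1)}

On a pointed compact curve $X$, let $\mathbb L$ be the tautological variation of mixed Hodge structure \cite{HZ} whose fibre is $\Q\pi_1(X)$ modulo the square of the augmentation ideal. It is an extension of $\Q$ by the constant variation $H_1=H_1(X,\Q)$. A loop $\gamma$ adds its homology class to any lift of $1$.

Take $X=\C/\Z[i]$, and give $\Q(i)$ the type $(0,0)$. Let $\V$ be the push-out of $\mathbb L\otimes\Q(i)$ along the complex multiplication $H_1\otimes\Q(i)\to H_1$. It has weights $-1$ and $0$. As a filtered flat bundle, $\V_\C=\mathbb L_\C/H_1^{-1,0}\oplus\mathbb L_\C/H_1^{0,-1}$. On the first summand, $F^0$ is everything and $F^1=0$. It has a smooth frame with $De_0=d\bar z\,e_1$ and $De_1=0$.

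For this summand, $d_1:E_1^{0,1}\to E_1^{1,1}$ is the operator $\partial$ on the $L_2$ Dolbeault cohomology of $\C$. After Fourier transform, $\bar\partial$ is $(f_0,f_1)\mapsto(\zeta f_0,f_0+\zeta f_1)$, and $\partial$ is multiplication by $\pm\bar\zeta$. The map $(g_0,g_1)\mapsto g_0-\zeta g_1$ identifies both Dolbeault groups with $L_2/\zeta^2L_2$, where the functions are taken on $|\zeta|<1$. Multiplication by $\bar\zeta$ is nonzero on this quotient. So $d_1\neq0$.

\subsection{Proof of Theorem \ref{thm4}(2)}

Let $E=\C/\Gamma$ be an elliptic curve and $X$ the blow-up of $E\times E$ at the origin. The strict transforms $E_1,E_2,E_3$ of $\{0\}\times E$, $E\times\{0\}$ and the diagonal are disjoint. Let $U$ be the complement of these curves and of the exceptional curve, and put $\MM=Rj_*\Q_U[2]$. Pull back the covering $\C\to E$ by the first projection.

A basis of $\Gamma$ identifies $l_2\Gamma$ with the space $L_2$ of a real two-torus, on which the generators act by functions $t_1,t_2$. Put $s_i=t_i-1$ and $\varrho=(|s_1|^2+|s_2|^2)^{1/2}$.

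The covering is trivial over $E_1$, and removing a point from $E_1$ does not change its $H^1$. So the residue along $E_1$ is a bounded real filtered map
$$\mathrm{res}:\bar H^0(\MM)\to H^1(E_1)(-1)\otimes l_2\Gamma\cong\Gamma\otimes L_2=L_2^{\oplus2}.$$
It kills $W_2$. It maps $F^2$ into $vL_2$ and $(F^2)^\dagger$ into $\bar vL_2$, for a vector $v=(v_1,v_2)\in\C^2$ whose coordinates are linearly independent over $\R$.

We compute $\mathrm{res}(W_3)$. The subspace $W_3H^0(\MM)$ is the kernel of the map to the Hilbert space $H^0(\Gr_4^W\MM)=(l_2\Gamma)^3$, so its image in $\bar H^0(\MM)$ is already closed. By the Gysin sequence and Poincar\'e duality, $\mathrm{res}(W_3)$ is the projection to the first factor of the kernel of
$$\bigoplus_{i=1}^3H_1(E_i,\HH)\to H_1(X,\HH)=H_1(\Gamma,L_2)\oplus(L_2/\varrho L_2)^{\oplus2}.$$
The group $H_1(\Gamma,L_2)$ is a quotient of $\mathcal Z=\{c\in L_2^{\oplus2}:s_1c_1+s_2c_2=0\}$. The map above is $(a,[c],[c'])\mapsto([c+c'],[a+c'])$. Therefore $\mathrm{res}(W_3)=\mathcal Z+\varrho L_2^{\oplus2}$.

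If $fv$ lies in this space, then $f(s_1v_1+s_2v_2)\in\varrho^2L_2$. Near the origin of the torus, $|s_1v_1+s_2v_2|$ is comparable to $\varrho$. So $f\in\varrho L_2$, and the same holds for $\bar v$. Thus $\mathrm{res}$ maps the subspace $F^2+(F^2)^\dagger$ of $\Gr_3^W$ into $\varrho L_2^{\oplus2}$. But $(s_2,-s_1)/\varrho$ lies in $\mathcal Z$, and it does not lie in $\varrho L_2^{\oplus2}$ because $1/\varrho\notin L_2$. So $F^2+(F^2)^\dagger\neq\Gr_3^W$.

\subsection{Proof of Theorem \ref{thm4}(3)}

Let $X$ have genus two, and let $a_1,b_1,a_2,b_2$ be standard generators of $G=\pi_1(X)$. Let $G$ act on $\sH=l_2\Z$ as follows: $(a_1y)(t)=y(t+1)$, $a_2$ exchanges the values at $0$ and $1$, and the $b_i$ act trivially. This is the local system of a connected non-Galois covering, and it has no nonzero invariant vector.

Take $\V=\mathbb L^\vee$, an extension of $H^1(X,\Q)$ by $\Q$. The fibre of $\V\otimes\HH$ is $\sH\oplus\mathrm{Hom}(G,\sH)$. The coboundary of an element $(y,x)$ is the cocycle
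\begin{equation}\label{cobound}
\gamma\mapsto\big((\gamma-1)y+\gamma x(\gamma),\ (\gamma-1)\circ x\big).
\end{equation}
Consider the real filtered map $\kappa:\bar H^1(X,\HH)\to\bar H^1(X,\V\otimes\HH)$, whose image lies in $W_1$. A cocycle $h$ gives a class in $\ker\kappa$ if and only if $(h,0)$ is a pointwise limit of coboundaries \eqref{cobound} of elements $(y_n,x_n)$.

\emph{The kernel of $\kappa$ is not zero.} Let $\chi$ be a test function on $\R$ with $\chi(t)=t$ near $0$. Put $y_n(t)=n\chi(t/n)$ and $x_n(a_1)=(a_1^{-1}-1)y_n$, and let $x_n$ vanish on the other generators. Then $(a_1-1)x_n(a_1)$ is a second difference of $y_n$, of norm $O(n^{-1/2})$. For large $n$, $(a_2-1)x_n(a_1)=0$, and the first component of \eqref{cobound} is the cocycle $h$ with
$$h(a_2)=\delta_0-\delta_1,\qquad h(a_1)=h(b_1)=h(b_2)=0.$$
So $\kappa[h]=0$. The continuous linear form $h\mapsto h(a_2)(0)-h(a_1)(0)$ vanishes on coboundaries and takes the value $1$ on our cocycle. So $[h]\neq0$.

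\emph{The kernel of $\kappa$ contains no nonzero class of type $(1,0)$.} Suppose $\kappa[h]=0$. Then $h(b_i)=\lim x_n(b_i)$, and $(\gamma-1)x_n(b_i)\to0$ for all $\gamma$. So $h(b_i)$ is invariant, hence zero. Thus $h$ comes from the free group on $a_1,a_2$, and its cup product with $h^\dagger$ vanishes. By the Hodge--Riemann relations, $[h]=0$ if it has type $(1,0)$.

Let $0\neq u\in\ker\kappa$. If $\kappa(u^{1,0})$ were zero, then $u^{1,0}$ and $(u^{0,1})^\dagger$ would both lie in the kernel, and $u$ would be zero. So $\kappa(u^{1,0})=-\kappa(u^{0,1})$ is a nonzero element of $W_1\cap F^1\cap(F^1)^\dagger$. Finally $W_0=0$, because $\V[1]$ has weights $1$ and $2$.

\section*{Concluding remarks}

The reduction in Theorem \ref{thm1}(4) cannot be omitted. For the universal covering of an elliptic curve and $\MM=\Q[1]$, Example \ref{plane} gives $H^{-1}(\MM)=0$ and $H^1(\MM)\neq0$. In the same example $H^0(\MM)=H^0_-\neq0$, so the second weight in Theorem \ref{thm1}(2) does occur. In the normal crossing case, Proposition \ref{analytic} shows that $H^k_-$ is isomorphic, up to a Tate twist, to the torsion of $H^{k+1}_+$. We have not proved this relation for a general pure Hodge module, for which we only have the criterion of Theorem \ref{thm1}(3).

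\end{document}
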